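\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Conditional stability and asymptotic stability in the energy space\\ of trains of $N$ solitary gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two-dimensional water waves in finite depth, without surface tension. We prove that a sum of $N$ small solitary waves, with distinct velocities of either sign, far apart and ordered by velocity, is stable in the energy norm as long as the flow stays bounded in a H\"older norm. If the bound holds for all time, the flow converges to a sum of $N$ solitary waves in the supercritical region. The same is true for regular waves of any amplitude, provided that each one is linearly stable. The proof adapts the monotonicity method of Martel, Merle and Tsai. No coercive functional is available, and we use instead an exact relative energy identity and the linear decay theorem of Pego and Sun.
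\end{abstract}

\section{Introduction}

We study the irrotational motion of an ideal fluid in the domain $\Omega(t)=\{-1<y<\eta(t,x)\}$, with free surface $\Sigma(t)$. Gravity and depth are equal to $1$. The velocity $u=(u^x,u^y)$ and the pressure $P$ satisfy
\begin{equation}\label{ww}
\left\{\begin{aligned}
&\pa_tu+u\cdot\nabla u+\nabla P+e_y=0,\quad \dv u=\curl u=0&&\text{in }\Omega(t),\\
&P=0,\quad \pa_t\eta=u\cdot n,\quad\text{where } n=(-\pa_x\eta,1),&&\text{on }\Sigma(t),\\
&u^y=0&&\text{on }y=-1.
\end{aligned}\right.
\end{equation}
By a solution we mean one with $\inf(1+\eta)>0$, such that $\eta$ and the tangential velocity $u\cdot(1,\pa_x\eta)|_\Sigma$ are continuous in time with values in $H^3(\R)$ and $H^2(\R)$. See \cite{La} for the local theory. Such solutions are classical, and $u,P+y\in H^2(\Omega(t))$, which justifies the integrations by parts below. They conserve the energy
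\[
\int\cH\,dx,\qquad \cH(t,x)=\frac12\eta^2+\frac12\int_{-1}^\eta|u|^2dy .
\]

Solitary waves are nontrivial solutions $(\eta_c(x-ct),u_c(x-ct,y))$ that decay as $|x|\to\infty$. They exist for $c>1$ close to $1$ (Friedrichs and Hyers \cite{FH}, Beale \cite{Be}). The symmetry $(x,u^x)\mapsto(-x,-u^x)$ gives the waves with $c<-1$. We write $\Omega_c$ for the fluid domain of the wave, $H(c)$ for its energy, and $P_c=-y+cu_c^x-\frac12|u_c|^2$ for its pressure.

The question addressed here is whether a train of several such waves persists for all positive times. The following is known.

\smallskip
-- For the subcritical generalized KdV equations, Martel, Merle and Tsai \cite{MMT} proved that an ordered sum of $N$ distant solitons is stable and asymptotically stable in $H^1$. Their method has been applied to other models, for instance in \cite{BGS}. Mizumachi \cite{Mz1,Mz2} treated one and several small solitary waves of FPU lattices, by combining monotonicity with weighted linear decay of the type introduced in \cite{PW}. For the Euler--Poisson system, a conditional result on one wave is in \cite{BCM}.

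\smallskip
-- For water waves with strong surface tension, Mielke \cite{Mi} and Buffoni \cite{Bu} proved variationally that one solitary wave is stable, conditionally on a bound in a stronger norm. In that setting, Ming, Rousset and Tzvetkov \cite{MRT} constructed multi-solitons.

\smallskip
-- Without surface tension, the energy-momentum functional is infinitely indefinite \cite{BS}. Pego and Sun \cite{PS} proved the linear asymptotic stability of one small wave, and Rousset and Sun \cite{RS} its transverse linear stability. Some waves close to the highest one are linearly unstable \cite{Li}. Several waves have been described on the long but finite time scale of the KdV approximation \cite{Cr,SW}; see also \cite{CG}.

\smallskip
We know of no stability theorem, uniform in time, for $N\ge2$ solitary waves of the free surface Euler equations, with or without surface tension. We prove one for \eqref{ww}.

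\medskip
We first say which waves are allowed. Let $H^s_a=\{f:e^{ax}f\in H^s(\R)\}$ and $Z_a=L^2_a\times H^{1/2}_a$. For a wave of speed $c>1$, set $V=u^x_c(x,\eta_c(x))$ and $g=-\pa_yP_c(x,\eta_c(x))$. In the moving frame, the linearization of \eqref{ww} is $\pa_tv=\cA v$, where
\[
\cA(\zeta,\varphi)=\big(\pa_x((c-V)\zeta)+G\varphi,\ (c-V)\pa_x\varphi-g\zeta\big),\qquad
G\varphi=-\pa_x\int_{-1}^{\eta_c}\pa_x\Phi\,dy .
\]
Here $\Phi$ is harmonic in $\Omega_c$, has trace $\varphi$ on the surface, and satisfies $\pa_y\Phi=0$ at the bottom and $e^{ax}\Phi\in H^1(\Omega_c)$. Let $\Phi_c$ be the potential of $u_c$ that vanishes at $x=+\infty$. The neutral modes
\[
v_1=(\pa_x\eta_c,V),\qquad v_2=\big(\pa_c\eta_c,(\pa_c\Phi_c)(x,\eta_c(x))\big)
\]
satisfy $\cA v_1=0$ and $\cA v_2=-v_1$. We denote their span by $\cN$.

\medskip\noindent{\bf Definition.} A speed $c_0>1$ is \emph{admissible} if there are solitary waves $(\eta_c,u_c)$ for $c$ near $c_0$, and numbers $a,\mu$ with
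\[
0<2a<\mu,\qquad a\le\tfrac13,\qquad 2a^2<1-c_0^{-2},
\]
such that the following holds.

(H1) \emph{Regularity.} There is a continuous function $h$, equal to $1$ outside a compact set, with $\eta_{c_0}<h\le1$, such that $u_c$ extends as a divergence and curl free field to $\cU=\{-1\le y\le h(x)\}$. The family is $C^2$ in $c$, and
$|\pa_c^i\nabla^ku_c|+|\pa_c^i\pa_x^k\eta_c|\le C_ke^{-\mu|x|}$ for $i\le2$ and all $k$. At $c=c_0$, we have $\sup_{\Omega_c}u^x_c<c$ and $\inf g>0$.

(H2) \emph{Linear stability.} At $c=c_0$, the operator $\cA$ with domain $H^1_a\times H^{3/2}_a$ generates a $C^0$ semigroup on $Z_a$. For some $\beta>0$, we have $\dist(e^{t\cA}v,\cN)\le Ce^{-\beta t}\|v\|_{Z_a}$ for $t\ge0$.

A speed $c_0<-1$ is admissible if $-c_0$ is.

\medskip
We extend $u_c$ by $0$ outside $\cU$. For $\bc,\bx\in\R^N$ and $J\subset\R$, the energy distance on $J$ between the solution and a sum of waves is defined by
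\[
d_J(t;\bc,\bx)^2=\int_J\Big(\Big|\eta-\sum_j\eta_{c_j}(x-x_j)\Big|^2+\int_{-1}^{\eta}\Big|u-\sum_ju_{c_j}(x-x_j,y)\Big|^2dy\Big)dx .
\]
We write $d=d_\R$.

\begin{theorem}[Stability of a train of $N$ solitary waves]\label{main}
Let $c_1^0<\dots<c_N^0$ be admissible, and let $1<\sigma<\min_j|c_j^0|$. There exist $\gamma,A_0,\alpha_0>0$ with the following property. Let $M\ge1$, and let $(\eta,u)$ be a solution of \eqref{ww} on $[0,T)$, $T\le\infty$, such that
\begin{equation}\label{M}
\|\eta(t)\|_{C^{2,1/2}(\R)}+\|u(t)\|_{C^{1,1/2}(\Omega(t))}\le M\quad\text{for }0\le t<T.
\end{equation}
Assume that for some $\bx^0\in\R^N$ and $\alpha,L>0$,
\begin{equation}\label{init}
d(0;\bc^0,\bx^0)\le\alpha,\qquad x^0_{j+1}-x^0_j\ge L,\qquad \bar\alpha:=\alpha+e^{-\gamma L}\le\alpha_0M^{-5}.
\end{equation}
Then there are $C^1$ functions $x_1(t),\dots,x_N(t)$ such that:

(i) Stability. For all $t\in[0,T)$,
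\[
d(t;\bc^0,\bx(t))+\sum_j|\dot x_j(t)-c_j^0|\le A_0\bar\alpha .
\]

(ii) Asymptotic stability. If $T=\infty$, there are $c_j^\infty$ with $|c_j^\infty-c_j^0|\le A_0\bar\alpha$ such that
\[
d_{\{|x|>\sigma t\}}(t;\bc^\infty,\bx(t))\to0,\qquad \dot x_j(t)\to c_j^\infty\qquad\text{as }t\to\infty .
\]
\end{theorem}

For small waves, (H1) and (H2) are verified in the Appendix.

\begin{corollary}[Small amplitudes]\label{cor}
There is $c_*>1$ such that every $c$ with $1<|c|<c_*$ is admissible. Thus Theorem \ref{main} applies to any number of waves with distinct velocities in this range.
\end{corollary}

\noindent{\bf Remark 1.} The result is conditional, in the sense of \cite{Mi,Bu}: we do not prove global existence or \eqref{M}. Some such assumption is to be expected at present, since global existence is not known even near the state of rest. The bound \eqref{M} follows from a bound in the class $H^3\times H^2$ above, and $M$ may be large. Since $A_0$ and $\alpha_0$ do not depend on $M$ or $T$, the train cannot break up before the norm in \eqref{M} exceeds $(\alpha_0/\bar\alpha)^{1/5}$.

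\medskip\noindent{\bf Remark 2.} No weight or symmetry is imposed on the perturbation. The waves may travel in both directions, with no condition on the ratios of their amplitudes. They recede from each other, and collisions are not studied. For large waves, (H1) and (H2) remain assumptions.

\medskip
We now outline the proof. The idea that we take from \cite{MMT} is to place a step weight next to each wave. Waves ordered by speed outrun everything that they emit, so the conserved quantity ahead of each step is almost nonincreasing. These quantities measure partial sums over the waves, from which each speed is recovered.

In \cite{MMT} the argument is closed by a coercive quadratic form, which does not exist here. We use the steps in a second way: the decrease of the energy ahead of a wave measures the perturbation that passes through it. To this end we derive an exact identity for the relative energy (\S2.1), a free boundary form of the relative entropy method \cite{Da}. Its flux contains the pressure, which we estimate with a sharp constant (\S2.2). Local conservation laws for \eqref{ww} were used for another purpose in \cite{AIT}.

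We obtain monotonicity up to a compact term near each wave (\S2.3). That term is absorbed thanks to (H2), by a compactness argument in the spirit of Martel and Merle \cite{MM} (\S2.4). The estimates close by induction, from the leading waves inwards (\S3). Convergence is proved in \S4.

\section{Decomposition and properties of a flow close to a train of $N$ waves}

Constants $C$ depend only on the $N$ waves and on $\sigma$, unless indicated. The exponents attached to $c_j^0$ are denoted by $a_j,\mu_j$. Statements on one wave are given for $c_j^0>1$; the other case follows by reflection.

\subsection{Decomposition of the flow and relative energy}

\begin{lemma}[Nondegeneracy]\label{nondeg}
At an admissible speed, $\pa_x\eta_c$ and $\pa_c\eta_c$ are linearly independent, and $H'(c)\ne0$.
\end{lemma}

\begin{proof}
Solitary waves satisfy Starr's identity $(c^2-1)\int\eta_c=\frac32\int\eta_c^2$ (see \cite{Mc}). If $\pa_c\eta_c$ were a multiple of $\pa_x\eta_c$, differentiation in $c$ would give $\int\eta_c=0$, hence $\eta_c=0$.

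Next, $\mathcal L(\zeta,\varphi)=\int(V\zeta-\varphi\,\pa_x\eta_c)$ is a nonzero bounded form on $Z_a$, and $\mathcal Lv_1=0$. On the surface, $u_c\cdot n=-c\,\pa_x\eta_c$ and $\frac12|u_c|^2+\eta_c=cV$. This gives $H'(c)=c\,\mathcal Lv_2$. Since $G$ is symmetric and $\cA v_1=0$, integration by parts gives $\mathcal L\cA=0$. If $H'(c)=0$, then $\mathcal L$ vanishes on $\cN$, and (H2) implies $\mathcal Lv=\mathcal Le^{t\cA}v\to0$ for every $v$. This is absurd.
\end{proof}

Choose $Y_{j,1},Y_{j,2}\in C_c^\infty(-r_0,r_0)$ dual in $L^2$ to $\pa_x\eta_c,\pa_c\eta_c$ at $c=c_j^0$. Given parameters $(c_j,x_j)$, let $\eta_j,u_j,P_j$ be the wave of speed $c_j$ translated by $x_j$, and set
\[
\zeta=\eta-\sum_j\eta_j,\qquad \bar u=\sum_ju_j,\qquad z=u-\bar u .
\]
We fix the parameters by the conditions
\begin{equation}\label{orth}
\int\zeta\,Y_{j,i}(x-x_j)\,dx=0,\qquad 1\le j\le N,\quad i=1,2.
\end{equation}
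If $\|\zeta\|_{L^2}$ and $|\bc-\bc^0|$ are small and the $x_j$ are far apart, the Jacobian of \eqref{orth} is close to a diagonal matrix with entries $\pm1$. By the implicit function theorem, \eqref{init} yields initial parameters with
\begin{equation}\label{init2}
|\bc(0)-\bc^0|+|\bx(0)-\bx^0|\le C\alpha .
\end{equation}
They extend as $C^1$ functions of $t$ while these smallness and separation conditions hold.

In the rest of \S2, $\delta>0$ is small and $L$ is large in terms of $\delta$. We assume that \eqref{orth} holds on $[0,t^*]$, that $|\bx(0)-\bx^0|\le1$, and that
\begin{equation}\label{S}
d(t;\bc(t),\bx(t))+|\bc(t)-\bc^0|+\|\zeta\|_{C^2}+\|z\|_{C^1(\Omega(t))}\le\delta,\qquad x_{j+1}-x_j\ge L/2 .
\end{equation}
In particular, $\eta<1$ and every $u_j$ is smooth in a neighborhood of $\Omega(t)$. We put
\[
\chi_j=\sech(\mu_j(x-x_j)),\quad \chi=\sum_j\chi_j,\quad p_j=|\dot c_j|+|\dot x_j-c_j|,\quad \iota(t)=e^{-2\gamma(L+t)} .
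\]
The number $\gamma>0$ is so small, in terms of the speeds and exponents, that each of the finitely many exponentially small interaction terms below is $O(\iota)$.

\begin{lemma}[Modulation equations]\label{mod}
We have $p_j\le C\delta$ and $x_{j+1}-x_j\ge L-2+t/C$. Let $X=x-x_j(t)$, let $V$ be that of the wave $c_j^0$, and set $B=(c_j^0-V)\zeta-\int_{-1}^\eta z^xdy$. Then
\begin{equation}\label{modeq}
\Big|\dot x_j-c_j-\int BY_{j,1}'\,dX\Big|+\Big|\dot c_j+\int BY_{j,2}'\,dX\Big|\le C\delta\, d_{\{|X|<r_0\}}(t;\bc,\bx)+C\iota .
\end{equation}
\end{lemma}

\begin{proof}
We have $\pa_t\eta+\pa_x\int_{-1}^\eta u^xdy=0$ and $\int_{-1}^{\eta_k}u_k^xdy=c_k\eta_k$. Therefore
\begin{equation}\label{mass}
\pa_t\zeta+\pa_x\Big(\int_{-1}^\eta z^xdy+\sum_k\int_{\eta_k}^\eta u_k^xdy\Big)=\sum_k\big((\dot x_k-c_k)\pa_x\eta_k-\dot c_k\pa_c\eta_k\big).
\end{equation}
Differentiating \eqref{orth} gives a linear system for the $(\dot x_k-c_k,-\dot c_k)$. Its matrix is $I+O(\delta)$ and its right side is $O(\delta)$. This proves the first two claims. Consequently, for bounded $X$, the terms $k\ne j$ in \eqref{mass} are $O(\iota)$, and $\int_{\eta_j}^\eta u_j^xdy=V\zeta+O(\delta|\zeta|+\iota)$. The system then reads \eqref{modeq}.
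\end{proof}

Define $\bar P=-y+\sum_jc_ju_j^x-\frac12|\bar u|^2$ and $q=P-\bar P$. Since each $u_j$ is curl free,
\begin{equation}\label{zeq}
\pa_tz+u\cdot\nabla z+z\cdot\nabla\bar u+\nabla q=-f,\qquad f=\sum_j\big(\dot c_j\pa_cu_j-(\dot x_j-c_j)\pa_xu_j\big).
\end{equation}
At a point $x$ whose nearest wave has index $k$, we have $\chi_j\le C\iota\chi^{1/2}$ for $j\ne k$. So $\bar P$ and its derivatives agree there with those of $P_k$, up to $O(\iota\chi^{1/2})$. As $\inf g>0$, the function $\bar P$ vanishes on a graph $y=\bar\eta(t,x)=\sum_j\eta_j+O(\iota\chi^{1/2})$. Near this graph, $-\pa_y\bar P\ge1/C$ and $-\pa_y\bar P=1+O(\chi)$. We introduce
\[
\Pi=\int_{\bar\eta}^\eta(-\bar P)\,dy,\qquad e=\Pi+\frac12\int_{-1}^\eta|z|^2dy,\qquad E_w=\int we\,dx,\qquad E=\int e\,dx .
\]
Then $\Pi$ is comparable to $(\eta-\bar\eta)^2$, so that $E^{1/2}+\iota$ is comparable to $d(t;\bc,\bx)+\iota$. Moreover,
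\begin{equation}\label{basic}
q^2|_\Sigma=\bar P^2|_\Sigma\le2\big(1+C(\delta+\chi)\big)\Pi,\qquad p_j^2\le C\int_{|x-x_j|<r_0}e\,dx+C\iota^2 .
\end{equation}

\begin{lemma}[Relative energy identity]\label{rel}
Let $w(t,x)\ge0$ be bounded in $C^1$. Then
\begin{equation}\label{id}
\frac{dE_w}{dt}=\int_\Omega(\pa_tw+u^x\pa_xw)\frac{|z|^2}2+\int\!\!\int_{\bar\eta}^\eta(\pa_tw+\bar u^x\pa_xw)(-\bar P)\,dy\,dx+\int_\Omega qz^x\pa_xw+\mathcal R,
\end{equation}
where
\[
|\mathcal R|\le C\int w\Big(\chi e+\Big(\sum_kp_k\chi_k+\iota\chi^{1/2}\Big)e^{1/2}\Big)dx .
\]
\end{lemma}

\begin{proof}
The domain is transported by $u$, and $q=-\bar P$ on $\Sigma$. Hence, by \eqref{zeq},
\[
\frac d{dt}\int_\Omega w\frac{|z|^2}2=\int_\Omega\Big((\pa_tw+u^x\pa_xw)\frac{|z|^2}2+qz^x\pa_xw-wz\cdot(z\cdot\nabla\bar u+f)\Big)+\int(w\bar P\,z\cdot n)|_\Sigma\,dx .
\]
Since $\bar P=0$ on $y=\bar\eta$ and $\dv\bar u=0$, we also have
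\[
\frac d{dt}\int w\Pi\,dx=-\int\big(w\bar P\,(\pa_t\eta-\bar u\cdot n)\big)|_\Sigma\,dx-\int\!\!\int_{\bar\eta}^\eta(\pa_t+\bar u\cdot\nabla)(w\bar P)\,dy\,dx .
\]
As $\pa_t\eta-\bar u\cdot n=z\cdot n$, the surface terms cancel. We obtain \eqref{id} with
\[
\mathcal R=-\int_\Omega wz\cdot(z\cdot\nabla\bar u+f)-\int\!\!\int_{\bar\eta}^\eta w\,(\pa_t+\bar u\cdot\nabla)\bar P\,dy\,dx .
\]
If $k$ is the nearest wave, then $(\pa_t+\bar u\cdot\nabla)\bar P=(u_k-c_ke_x)\cdot\nabla P_k+O(p_k\chi_k+\iota\chi^{1/2})$. The first term vanishes on $y=\eta_k$, which is a streamline and a level line of $P_k$. It is therefore $O(\chi_k|y-\eta_k|)$, and the bound on $\mathcal R$ follows.
\end{proof}

The same computation with $\bar u=0$, $\bar P=-y$, $\bar\eta=0$ gives the usual flux formula
\begin{equation}\label{flux}
\frac d{dt}\int w\cH\,dx=\int\pa_tw\,\cH\,dx+\int_\Omega\Big(\frac{|u|^2}2+P+y\Big)u^x\pa_xw .
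\end{equation}

\subsection{Control of the pressure}

For $0<a\le\frac13$, set $\lambda(a)=(1-2a^2)^{-1/2}$. This number bounds the speed of the energy in the presence of a weight of exponent $2a$. Admissibility requires $\lambda(a_j)<|c_j^0|$.

\begin{lemma}[Weighted bounds on the pressure]\label{press}
Let $\omega$ be a positive multiple of a translate of $\sech^2(ax)$, where $0<a\le\frac13$.

(i) We have $\displaystyle\int_\Omega\omega\,(\eta-y)^{-1/2}q^2\le C\int\omega e\,dx$.

(ii) Let $r\ge1$, and let $J\subset\R$ be a closed set at distance at least $2r$ from all the $x_k$. If $J_r$ is the $r$-neighborhood of $J$, then
\[
\int_{\Omega\cap\{x\in J\}}\omega|q||z|\le\lambda(a)\int_{J_r}\omega e\,dx+C\Big(\delta+\frac1r\Big)\int\omega e\,dx .
\]
\end{lemma}

\begin{proof}
The divergence of \eqref{zeq} gives $-\Delta q=\dv F$, where $F=z\cdot\nabla(z+2\bar u)$. Note that $|F|\le C(\delta+\chi)|z|$. At the bottom, $\pa_yq=F^y=0$. Let $\theta\ge0$ vanish on $\Sigma$, with $\pa_y\theta=0$ at the bottom. We multiply the equation by $2\theta q$, integrate by parts, and use $2|F\cdot\nabla q|\le2|\nabla q|^2+\frac12|F|^2$. We find
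\begin{equation}\label{bar}
\int_\Omega(-\Delta\theta)q^2\le\int(-\nabla\theta\cdot n)\,q^2|_\Sigma\,dx+\int_\Omega\Big(\frac12\theta|F|^2+2|q||F||\nabla\theta|\Big).
\end{equation}
We shall use that $|\omega'|\le2a\omega$ and $|\omega''|\le4a^2\omega$.

(i) The function $\Theta=\omega\cos(\frac34(y+1))$ is comparable to $\omega$ for $-1\le y\le1$. It satisfies $-\Delta\Theta\ge(\frac9{16}-\frac49)\Theta$, and $\pa_y\Theta=0$ at the bottom. Using a multiple of $\Theta$ as a supersolution, we solve $-\Delta\theta_0=\omega$ with the above boundary conditions and $0\le\theta_0\le C\omega$. Since $\eta$ is bounded in $C^2$, local elliptic estimates give $|\nabla\theta_0|\le C\omega$.

Let $\Gamma(s)\ge0$ be equal to $s-s^{3/2}$ near $s=0$, smooth for $s>0$, and supported in $s<\frac12\inf(1+\eta)$. Then
\[
-\Delta\big(\omega\Gamma(\eta-y)\big)\ge\omega\Big(\frac34(\eta-y)^{-1/2}-C_1\Big).
\]
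We apply \eqref{bar} to $\theta=C_1\theta_0+\omega\Gamma(\eta-y)$, for which $\theta+|\nabla\theta|\le C\omega$. Then (i) follows from \eqref{basic} and Young's inequality.

(ii) Let $0\le k\le1$ be equal to $1$ on $J$ and supported in $J_r$, with $|k'|+|k''|\le C/r$. Set $\rho=k\omega$, $\tau=\delta+1/r$, and
\[
\theta=\tfrac12\rho(x)\big((1+\eta)^2-(1+y)^2\big).
\]
On $J_r$, the functions $\chi$, $\eta$, $\pa_x\eta$ and $\pa_x^2\eta$ are $O(\tau)$. Thus
\[
-\Delta\theta\ge(1-2a^2)\rho-C\tau\omega,\qquad -\nabla\theta\cdot n=\rho(1+\eta)|n|^2\le\rho+C\tau\omega .
\]
From \eqref{bar}, \eqref{basic} and (i), we get $\lambda^{-2}\int_\Omega\rho q^2\le2\int\rho\Pi+C\tau\int\omega e$. We conclude with $|q||z|\le\frac\lambda2|z|^2+\frac1{2\lambda}q^2$.
\end{proof}

\subsection{Almost monotonicity of the energy ahead of each wave}

We use two kinds of steps. The first kind moves with the wave $j$. Write $a=a_j$, $\mu=\mu_j$ and $X=x-x_j(t)$. For $R=R_j\ge0$ and a constant $\Lambda$ fixed below, set
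\[
\Psi(X)=\frac{e^{2aX}}{1+e^{2a(X-R)}},\qquad \omega_j=\Psi',\qquad
W_j(X)=\Psi(X)\exp\Big(\Lambda\int_{-\infty}^X\sech(\mu s)\,ds\Big),
\]
and $D_j=\int\omega_je\,dx$. The weight $\omega_j$ is of the type considered in Lemma \ref{press}. It increases to $2ae^{2aX}$ as $R\to\infty$. Uniformly in $R$,
\begin{equation}\label{wt}
\chi_j\le C\omega_j,\qquad \chi_j\Psi\le Ce^{-(\mu-2a)|X|}\omega_j .
\end{equation}
In particular, $p_j^2\le C(D_j+\iota^2)$.

The second kind moves at a constant speed. Put $\sigma'=(1+\sigma)/2$, fix $a_0\in(0,\frac13]$ with $\lambda(a_0)<\sigma'$, and set $\psi(x)=\frac12(1+\tanh(a_0x))$.

\begin{lemma}[Almost monotonicity]\label{mono}
(i) Let $c_j^0>1$. There are $\Lambda,\kappa,C_2>0$ and a compact set $K\subset\{-1\le y<\eta_{c_j^0}(X)\}$, all independent of $R$, such that
\[
\frac{dE_{W_j}}{dt}\le-\kappa D_j+C_2\ell_j+C_R\Big(\sum_{k>j}D_k+\iota\Big),\qquad\text{where}\quad \ell_j=\int_K|z|^2\,dX\,dy+p_j^2 .
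\]

(ii) Let $w=\psi(x-m(t))$, where $\dot m$ is a constant not smaller than $\sigma'$. Then
\[
\frac{dE_w}{dt}\le-\kappa\int\psi'(x-m)\,e\,dx+C\Big(\sum_kD_k+\iota\Big).
\]
\end{lemma}

\begin{proof}
(i) We drop the index $j$ from $W,\omega,D$, and put $\lambda=\lambda(a)$. By \eqref{wt},
\[
W'\ge\Lambda\chi_jW,\qquad \omega\le W'\le C_\Lambda\omega ,
\]
and $W'/\omega$ converges to constants as $X\to\pm\infty$, uniformly in $R$. We estimate the terms of \eqref{id} in turn.

\emph{Transport.} By (H1), there is $0<\kappa_0\le(c_j^0-\lambda)/2$ such that $\dot x_j-u^x$ and $\dot x_j-\bar u^x$ are bounded below by
\[
\max\big(\kappa_0,\ c_j^0-C\delta-C\chi_j\big)-C\sum_{k\ne j}\chi_k .
\]
Also $W'\chi_k\le C_R\iota$ for $k\ne j$. So, for $r$ large, the first two terms of \eqref{id} add up to at most
\[
-\kappa_0\int W'e-\lambda\int_{|X|\ge r}W'e+C_R\iota .
\]

\emph{Remainder.} The wave $j$ contributes at most $C\Lambda^{-1}\int W'e+C_\Lambda p_jD^{1/2}$, where $C$ does not depend on $\Lambda$. We fix $\Lambda$ so that $C/\Lambda\le\kappa_0/4$. A wave $k>j$ contributes at most $C_R(D_k+\iota)$, since $W$ is bounded and $\chi_k\le C\omega_k$. A wave $k<j$ contributes at most $C_R\iota$, since $W\le Ce^{2aX}$. The term containing $\iota\chi^{1/2}$ is at most $C_R\iota$.

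\emph{Pressure flux away from the wave.} Apply Lemma \ref{press}(ii) to the two sets $\{\pm X\ge2r\}$, from which the $2r$-neighborhoods of the other $x_k$ are removed. On those neighborhoods, $W'\le C_{R,r}\iota$. Using the limits of $W'/\omega$, we get
\[
\int_{\Omega\cap\{|X|\ge2r\}}W'|q||z|\le\lambda\int_{|X|\ge r}W'e+\big(o(1)+C\delta\big)D+C_{R,r}\iota ,
\]
where $o(1)\to0$ as $r\to\infty$, uniformly in $R$. We fix $r$ so that $o(1)\le\kappa_0/8$.

\emph{Pressure flux near the wave.} Let $K=\{|X|\le2r,\ -1\le y\le\eta_{c_j^0}(X)-\varrho\}$. On the rest of $\Omega\cap\{|X|\le2r\}$ we have $\eta-y\le2\varrho$, if $\delta$ is small. By Lemma \ref{press}(i),
\[
\int_{\Omega\cap\{|X|\le2r\}}W'|q||z|\le C\varrho^{1/4}D+CD^{1/2}\Big(\int_K|z|^2\Big)^{1/2}.
\]
We choose $\varrho$ small, and then $\delta$ small. Adding the four bounds and using Young's inequality, we obtain (i) with $\kappa=\kappa_0/4$.

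(ii) The transport terms are at most $-(\sigma'-C\delta)\int\psi'e+C\int\chi e$. At distance at least $2r$ from the waves, the pressure flux is at most $(\lambda(a_0)+C\delta+C/r)\int\psi'e$. Fix $r$ large. Within distance $2r$ of $x_k$, the flux is at most $CD_k$, by Lemma \ref{press}(i) with the weight $\omega_k$. Finally, $\int\chi e+|\mathcal R|\le C(\sum_kD_k+\iota)$. This proves (ii), after decreasing $\kappa$.
\end{proof}

\subsection{Decay of the compact term}

The next lemma takes the place of the coercivity used in \cite{MMT}.

\begin{lemma}[Local decay]\label{decay}
Let $c_j^0>1$ and $\vartheta>0$. There are an integer $T_0\ge1$ and $R,C>0$ such that, for $\delta$ small and $L$ large, and whenever $[t,t+T_0+1]\subset[0,t^*]$,
\begin{equation}\label{dec}
\int_{t+T_0}^{t+T_0+1}\ell_j\le\frac{\vartheta}{T_0+1}\int_t^{t+T_0+1}D_j+C\iota(t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
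Write $c=c_j^0$ and $a=a_j$. The integer $T_0$ is chosen in Step 4. Suppose that the claim fails for this $T_0$. Then, for each integer $m$, there is a solution satisfying our assumptions with $\delta\le1/m$ and $L\ge m$, which violates \eqref{dec} with $R=C=m$. We translate the time interval to $I=[0,T_0+1]$ and work in the variable $X$, renamed $x$.

\smallskip
\emph{Step 1. Normalization.} Let $\nu^2=\int_ID_j$. We have $\ell_j\le C(D_j+\iota^2)$ uniformly in $R$. So the failure of \eqref{dec} implies that $\nu>0$ and $\sup_I\iota/\nu\to0$. Along a subsequence,
\[
\zeta/\nu\rightharpoonup\zeta_*,\qquad {\bf 1}_\Omega z/\nu\rightharpoonup z_*,\qquad(\dot x_j-c_j,-\dot c_j)/\nu\rightharpoonup(\pi_1,\pi_2),
\]
weakly in $L^2$ on $I$ times any bounded set. The surfaces converge to that of $\Omega_c$, locally in $C^2$. Thus $z_*$ is supported in $\overline{\Omega_c}$, is divergence and curl free in $\Omega_c$, and is tangent to the bottom.

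Since $\omega_j\to2ae^{2ax}$, the functions $e^{ax}\zeta_*$ and $e^{ax}z_*$ are square integrable over $I$ and space, with norms bounded independently of $T_0$. By the weighted Poincar\'e inequality, $z_*=\nabla\Phi$ for a unique $\Phi$ with $e^{ax}\Phi\in H^1(\Omega_c)$. Let $\varphi$ be the trace of $\Phi$, and $v=(\zeta_*,\varphi)$. Then
\begin{equation}\label{vb}
\int_I\|v\|_{Z_a}^2\le C,\qquad \int\zeta_*Y_{j,i}\,dx=0\quad\text{for a.e. }t\text{ and }i=1,2.
\end{equation}

\smallskip
\emph{Step 2. Convergence of $\ell_j$.} Let $\Xi(x,y)$ be a smooth compactly supported field, tangent to the bottom. By \eqref{zeq},
\begin{equation}\label{weak}
\frac d{dt}\int_\Omega z\cdot\Xi=\int_\Omega\Big(z\cdot\big((u-\dot x_je_x)\cdot\nabla\Xi\big)-\Xi\cdot(z\cdot\nabla\bar u+f)+q\dv\Xi\Big)+\int(\bar P\,\Xi\cdot n)|_\Sigma\,dx .
\end{equation}
By Lemma \ref{press}(i), the right side is $O(D_j^{1/2}+\iota)$. Hence $\nu^{-1}\int_\Omega z\cdot\Xi$ is bounded in $H^1(I)$, and it converges strongly in $L^2(I)$. By density, this convergence holds for every compactly supported $\Xi\in L^2$. In the same way, \eqref{mass} shows that $\nu^{-1}\int\zeta Y$ converges in $L^2(I)$ for every $Y\in C_c^\infty(\R)$.

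By \eqref{modeq}, the convergence to $(\pi_1,\pi_2)$ is therefore strong in $L^2(I)$, and $|\pi_1|+|\pi_2|\le C\|v\|_{Z_a}$. After reflection across the bottom, $z$ is harmonic in a fixed neighborhood of $K$. The mean value property and dominated convergence give $z/\nu\to z_*$ in $L^2(I\times K)$. Consequently,
\begin{equation}\label{ll}
\limsup\ \nu^{-2}\int_{T_0}^{T_0+1}\ell_j\le C\int_{T_0}^{T_0+1}\|v\|^2_{Z_a}.
\end{equation}

\smallskip
\emph{Step 3. The limit equation.} We claim that, in the sense of distributions,
\begin{equation}\label{lin}
\pa_tv=\cA v+\pi_1v_1+\pi_2v_2 .
\end{equation}
The first component is the limit of \eqref{mass} divided by $\nu$, because $\int_{\eta_j}^\eta u_j^xdy=V\zeta+O(\delta|\zeta|+\iota)$.

For the second component, take $\Xi=\nabla^\perp S=(-\pa_yS,\pa_xS)$ in \eqref{weak}, where $S\in C_c^\infty(\{y>-1\})$. The term containing $q$ disappears, and locally $\bar P|_\Sigma=-g\zeta+O(\delta|\zeta|+\iota)$. Let $b=u_c-ce_x$. As $\nabla b$ is symmetric and trace free,
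\[
z_*\cdot(b\cdot\nabla\Xi)-\Xi\cdot(z_*\cdot\nabla b)=z_*\cdot(b\cdot\nabla\Xi-\Xi\cdot\nabla b)=z_*\cdot\nabla^\perp(b\cdot\nabla S).
\]
The limit of \eqref{weak} divided by $\nu$ is thus
\[
\frac d{dt}\int_{\Omega_c}z_*\cdot\nabla^\perp S=\int_{\Omega_c}z_*\cdot\nabla^\perp(b\cdot\nabla S)-\int g\zeta_*k'\,dx+\int_{\Omega_c}\nabla(\pi_1u_c^x+\pi_2\pa_c\Phi_c)\cdot\nabla^\perp S,
\]
where $k(x)=S(x,\eta_c(x))$. Now $\int_{\Omega_c}\nabla\Phi\cdot\nabla^\perp S=\int\varphi k'$. Since $b$ is tangent to the surface, $b\cdot\nabla S=(V-c)k'$ there. As $k$ is an arbitrary test function, we obtain the $x$-derivative of the second component of \eqref{lin}. All the terms belong to $H_a^{-1/2}$ after averaging in time, and this space contains no nonzero constant. So \eqref{lin} holds.

\smallskip
\emph{Step 4. Conclusion.} Let $\tilde v=(\tilde\zeta,\tilde\varphi)$ be a mollification of $v$ in time. By \eqref{lin}, $\cA\tilde v(t)\in Z_a$. Since $c-V$ is bounded below, the second component gives $\tilde\varphi\in H^1_a$. The first then gives $\tilde\zeta\in H^1_a$, and the second gives $\tilde\varphi\in H^{3/2}_a$. Thus $\tilde v(t)$ lies in the domain of $\cA$. By Duhamel's formula and the invariance of $\cN$, we have $\tilde v(t)-e^{(t-s)\cA}\tilde v(s)\in\cN$.

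We remove the mollification and use (H2). The conditions in \eqref{vb} define a closed complement of $\cN$. Therefore, for almost all $s<t$,
\[
\|v(t)\|_{Z_a}\le C\dist(v(t),\cN)\le Ce^{-\beta(t-s)}\|v(s)\|_{Z_a}.
\]
Averaging over $s\in(0,1)$, we bound the right side of \eqref{ll} by $C_3e^{-2\beta T_0}$, with $C_3$ independent of $T_0$. Choose $T_0$ so that $C_3e^{-2\beta T_0}<\vartheta/(T_0+1)$. This contradicts the failure of \eqref{dec}.
\end{proof}

\section{Proof of stability in the energy norm}

For each wave, we apply Lemma \ref{decay} with $\vartheta=\kappa/(2C_2)$. This is legitimate because $\kappa$, $C_2$ and $K$ do not depend on $R$. The numbers $R_j$ are now fixed, and constants may depend on them. We then fix $\delta$ small enough for all of \S2. None of these choices involves $M$.

\begin{proposition}[A priori estimate]\label{apriori}
Assume \eqref{init} and \eqref{init2}, and that \eqref{orth} and \eqref{S} hold on $[0,t^*]$. Then
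\[
d(t;\bc(t),\bx(t))+|\bc(t)-\bc^0|\le C_4\bar\alpha\quad\text{on }[0,t^*],
\]
where $C_4$ does not depend on $M$ or $t^*$.
\end{proposition}

This follows from the next two lemmas. Note that $E(0)+\int_0^\infty\iota\le C\bar\alpha^2$.

\begin{lemma}[Control of the relative energy]\label{en}
We have $\displaystyle\sup_{[0,t^*]}E+\sum_j\int_0^{t^*}D_j\le C\bar\alpha^2$.
\end{lemma}

\begin{proof}
Lemma \ref{rel} with $w=1$ gives
\begin{equation}\label{E1}
|\dot E|\le C\Big(\sum_kD_k+\iota\Big)\le C(E+\iota).
\end{equation}
Let $c_j^0>1$. By Gronwall's lemma, $\ell_j\le C(E+\iota^2)\le C\bar\alpha^2$ for $t\le T_0+1$. We cover the rest of $[0,t^*]$ by consecutive unit intervals, starting from $t^*$, and sum \eqref{dec}. Almost every time belongs to at most $T_0+1$ of the long intervals. Hence
\[
\int_0^{t^*}\ell_j\le\frac{\kappa}{2C_2}\int_0^{t^*}D_j+C\bar\alpha^2 .
\]
We now integrate Lemma \ref{mono}(i). Since $E_{W_j}\ge0$ and $E_{W_j}(0)\le C\bar\alpha^2$,
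\[
\frac\kappa2\int_0^{t^*}D_j\le C\bar\alpha^2+C\sum_{k>j}\int_0^{t^*}D_k .
\]
All waves with $k>j$ move to the right. Descending induction from $j=N$ gives $\int_0^{t^*}D_j\le C\bar\alpha^2$ for the waves moving to the right. The others are treated by reflection, starting from $j=1$. Then \eqref{E1} bounds $E$.
\end{proof}

\begin{lemma}[Control of the speeds]\label{sp}
We have $|\bc(t)-\bc(0)|\le C\bar\alpha$ on $[0,t^*]$.
\end{lemma}

\begin{proof}
Let $c_j^0>1$. Fix $\sigma_j\in(\sigma,c_j^0)$, with $\sigma_j>c_{j-1}^0$ if $j>1$. Put
\[
m_j(t)=x_j^0-L/2+\sigma_jt,\qquad \mathcal I_j(t)=\int\psi(x-m_j)\,\cH\,dx .
\]
The point $m_j$ stays behind the wave $j$ and ahead of the waves $k<j$, at distance at least $(L+t)/C$ from every wave. We have $|u|\le|z|+C\chi$ and $|P+y|\le|q|+C\chi$. So \eqref{flux} and Lemma \ref{press}(i) give
\[
|\dot{\mathcal I}_j|\le C\int\psi'(x-m_j)\,e\,dx+C\iota .
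\]
The time integral of the right side is controlled by Lemma \ref{mono}(ii) and Lemma \ref{en}. Thus
\begin{equation}\label{Ivar}
\int_0^{t^*}|\dot{\mathcal I}_j|\le C\bar\alpha^2 .
\end{equation}
On the other hand, $\cH$ differs from the sum of the energy densities of the waves by $O(e+\chi e^{1/2}+\iota\chi^{1/2})$. Therefore
\begin{equation}\label{Isum}
\Big|\mathcal I_j-\sum_{k\ge j}H(c_k)\Big|\le C\Big(\int\psi(x-m_j)\,e\,dx\Big)^{1/2}+C\iota .
\end{equation}
It follows that each partial sum $\sum_{k\ge j}H(c_k(t))$ varies by at most $C\bar\alpha$. By subtraction, so does $H(c_j(t))$. Since $H'(c_j^0)\ne0$ by Lemma \ref{nondeg}, the claim follows. The waves moving to the left are treated by reflection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Assume that
\begin{equation}\label{boot}
d(t;\bc(t),\bx(t))+|\bc(t)-\bc^0|\le\alpha_1M^{-5},\qquad x_{j+1}-x_j\ge L/2 .
\end{equation}
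By \eqref{M} and interpolation, $\|\zeta\|_{C^2}\le C\|\zeta\|_{L^2}^{1/6}M^{5/6}\le C\alpha_1^{1/6}$. For $\alpha_1$ small, $\Omega(t)$ is then a uniformly Lipschitz domain on which $\bar u$ is smooth. A second interpolation gives $\|z\|_{C^1}\le C\|z\|_{L^2}^{1/5}M^{4/5}\le C\alpha_1^{1/5}$. We fix $\alpha_1$, independent of $M$, so that \eqref{boot} implies \eqref{S}.

If $\alpha_0$ is small, then $L$ is large, and \eqref{boot} holds strictly at $t=0$ by \eqref{init} and \eqref{init2}. On any interval $[0,t^*]$ where \eqref{boot} holds, Proposition \ref{apriori} and Lemma \ref{mod} improve it strictly, provided that $C_4\alpha_0<\alpha_1$. By continuity, the decomposition and Proposition \ref{apriori} extend to $[0,T)$. Replacing $\bc(t)$ by $\bc^0$ changes $d$ by $O(\bar\alpha)$. The bound on $\dot x_j-c_j^0$ follows from \eqref{basic}.
\end{proof}

\section{Proof of asymptotic stability}

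Let $T=\infty$. By Lemma \ref{en}, $\sum_kD_k+\iota$ is integrable on $[0,\infty)$.

\subsection{Behavior in the region $|x|>\sigma t$}

\begin{proposition}[Decay of the relative energy]\label{out}
We have $\int_{|x|>\sigma t}e\,dx\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $t_1>t_0>0$, and apply Lemma \ref{mono}(ii) with $m(t)=\sigma t_1+\sigma'(t-t_1)$. We obtain
\[
\frac12\int_{x>\sigma t_1}e(t_1)\,dx\le\int\psi\big(x-(\sigma-\sigma')t_1-\sigma't_0\big)\,e(t_0)\,dx+C\int_{t_0}^\infty\Big(\sum_kD_k+\iota\Big).
\]
For fixed $t_0$, the first term on the right tends to $0$ as $t_1\to\infty$, by dominated convergence. The second tends to $0$ as $t_0\to\infty$. The region $x<-\sigma t$ is symmetric.
\end{proof}

\subsection{Convergence of the speeds}

Let $c_j^0>1$. By \eqref{Ivar}, $\mathcal I_j(t)$ has a limit. Since $\sigma_j>\sigma$, the weight $\psi(x-m_j(t))$ tends to $0$ uniformly on $x\le\sigma t$. By Proposition \ref{out} and the bound on $E$, the right side of \eqref{Isum} tends to $0$. So the partial sums $\sum_{k\ge j}H(c_k(t))$ converge, and hence so does $H(c_j(t))$. By Lemma \ref{nondeg}, $c_j(t)$ has a limit $c_j^\infty$, and $|c_j^\infty-c_j^0|\le C_4\bar\alpha$. The same is true for the waves moving to the left.

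For large $t$, the interval $|x-x_j(t)|<r_0$ lies in $\{|x|>\sigma t\}$. By \eqref{basic} and Proposition \ref{out}, $p_j\to0$, so that $\dot x_j\to c_j^\infty$. Finally,
\[
d_{\{|x|>\sigma t\}}(t;\bc^\infty,\bx(t))\le C\Big(\int_{|x|>\sigma t}e\,dx\Big)^{1/2}+C\iota+C|\bc(t)-\bc^\infty|\to0 .
\]
This completes the proof of Theorem \ref{main}.\qed

\section*{Appendix: Admissibility of the small solitary waves}

We prove Corollary \ref{cor}. Let $\varepsilon=(1-c^{-2})^{1/2}$. We use two results of Pego and Sun \cite{PS}, valid for $\varepsilon$ small. Their units differ from ours by a constant rescaling of time and of the potential.

\smallskip
(A) (\cite[Theorem 5.1]{PS}, with weight exponent $3/2$.) There is a solitary wave of speed $c$ with the following description. Its domain is the image of the strip $-1<\operatorname{Im}\xi<0$ by a conformal map $Z$ preserving the bottom. On the real axis, $\varpi=\operatorname{Re}Z'-1$ has the form $\varepsilon^2\theta_\varepsilon(\varepsilon\xi)$, where $\theta_\varepsilon$ is even and bounded in $H^2_{3/2}$ as $\varepsilon\to0$. The function $\varpi$ depends smoothly on $\varepsilon$ in the corresponding weighted $H^1$ space.

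\smallskip
(B) (\cite[Theorem 3.1]{PS}, with $a=\varepsilon/2$.) For this wave, $\cA$ with domain $H^1_a\times H^{3/2}_a$ generates a $C^0$ semigroup on $Z_a$. There is $\beta>0$ such that $\|e^{t\cA}v\|_{Z_a}\le Ce^{-\beta t}\|v\|_{Z_a}$ for all $v$ that satisfy two symplectic orthogonality conditions.

\smallskip
Fix $c_0$ with $\varepsilon=\varepsilon(c_0)$ small, and take $a=\varepsilon/2$, $\mu=5\varepsilon/4$. The inequalities required of $a$ and $\mu$ hold.

\smallskip
\emph{Proof of (H1).} We use Lewy's reflection argument \cite{Le}. Write $\xi=\xi_1+i\xi_2$. The function $Z'-1$ is obtained from $\varpi$ by the Fourier multiplier $e^{-k(\xi_2+1)}/\cosh k$. For $-2\le\xi_2\le0$, this multiplier is bounded on $|\operatorname{Im}k|\le\mu$. By (A), for $c$ near $c_0$, the function $Z'$ is continuous on this doubled strip and
\begin{equation}\label{Zb}
|Z'-1|+|\operatorname{Im}Z-\xi_2|\le C\varepsilon^{3/2}e^{-\mu|\xi_1|},
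\end{equation}
with $C$ independent of $\varepsilon$. We normalize $Z$ by $Z(-i)=-i$.

The velocity is given by
\begin{equation}\label{vel}
u_c^x-iu_c^y=c\,(1-1/Z')\circ Z^{-1}.
\end{equation}
Bernoulli's law on the real axis reads $|Z'|^2(1-2c^{-2}\operatorname{Im}Z)=1$. Let $Z_*(\xi)=\overline{Z(\bar\xi)}$, which is holomorphic for $0<\xi_2<2$. On the real axis, $Q=Z-Z_*$ therefore solves
\[
Q'=\frac1{Z_*'\,(1+ic^{-2}Q)}-Z_*' .
\]
We regard this as a complex differential equation for $Q$ in $\xi_2\ge0$. Near each real point, Picard iteration gives a solution that is holomorphic for $\xi_2>0$ and continuous up to the axis. On the axis, it agrees with $2i\operatorname{Im}Z$ by uniqueness.

The right side is $O(|Q|+|Z_*'-1|)$. By Gronwall's lemma on vertical segments, the solution continues up to $\xi_2=3/2$, with $|Q|+|Q'|\le C\varepsilon^{3/2}e^{-\mu|\xi_1|}$. By Morera's theorem, $Z_*+Q$ extends $Z$ holomorphically, and \eqref{Zb} holds for $-2\le\xi_2\le3/2$. Differentiating the equation in $c$ gives the same decay for the $c$-derivatives of $Z'$, with constants depending on $c_0$.

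For $\varepsilon$ small, $Z$ is then univalent, its image contains the strip $-5/4\le y\le5/4$, and $\operatorname{Re}Z-\xi_1$ is bounded together with its $c$-derivatives. Formula \eqref{vel} and Cauchy's estimates give the bounds on $u_c$ in (H1), with $h=1$. They also give $|u_c|+|\nabla u_c|\le C\varepsilon^{3/2}$, so that $\sup u_c^x<c$ and $\inf g>0$. The bounds on $\eta_c$ follow from $P_c(x,\eta_c(x))=0$ and the implicit function theorem.

\smallskip
\emph{Proof of (H2).} The modes $v_1,v_2$ are independent, since $\cA v_2=-v_1\ne0$ and $\cA v_1=0$. The space $\cN$ is invariant, and none of its nonzero elements decays under $e^{t\cA}$. The subspace in (B) is closed and has codimension at most two. It is therefore a complement of $\cN$, and (H2) follows.\qed

\end{document}
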